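\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{construct}[thm]{Construction}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\til{\widetilde}

\title{Promoting Legendrian flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a contact structure with trivial Euler class on a closed $3$--manifold contains a Legendrian knot, in any prescribed free homotopy class, on which Legendrian surgery produces a transitive Anosov flow. Consequently, every plane field with trivial Euler class becomes homotopic to an Anosov foliation once the manifold is changed by a suitable homology cobordism.
\end{abstract}

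\maketitle

\section{Introduction}

Some geometric structures on $3$--manifolds exist whenever homotopy theory allows them to. Every oriented plane field can be deformed to a contact structure, and also to the tangent field of a foliation. Such structures are easy to produce, and their existence says nothing about the manifold.

Other structures are scarce, and are useful for that reason. Taut foliations, genuine laminations and Anosov flows all force the universal cover to be $\R^3$. It is natural to ask how far the scarce structures lie from the plentiful ones. In this paper we show that, for Anosov flows, the distance is a single Dehn surgery, and that one surgery can be arranged to leave all the homological information intact.

\subsection{The Anosov alternative}

Calegari \cite{Cal} proved that a co--orientable taut foliation of a closed, orientable, atoroidal $3$--manifold is transverse to a pair of very full genuine laminations, with one class of possible exceptions: weak stable foliations of Anosov flows with two--sided branching. So even within the theory of taut foliations, one is led to ask which manifolds carry Anosov flows, and which plane fields their foliations realize.

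On a fixed manifold there are severe constraints. Infinitely many hyperbolic $3$--manifolds have no Reebless foliation \cite{RSS}, and hence no Anosov flow. A closed hyperbolic $3$--manifold has only finitely many Anosov flows up to orbit equivalence \cite{BC,GL}. There is also one elementary constraint: the weak stable plane field contains the flow direction, so its Euler class is zero. We will see that this is the only constraint which survives homology cobordism.

\subsection{Dispersing walls}

The mechanism is familiar from dispersing billiards \cite{Sinai}. Along a geodesic in a surface, the width $u$ of a thin beam satisfies a second order linear equation. Positive curvature focuses the beam, but needs a definite time to do so. Suppose that every trajectory meets a wall well within this time, and that each wall adds a large positive multiple of $u$ to $u'$. Then no beam can focus, and the dynamics is hyperbolic whatever the curvature between the walls.

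A flow tangent to a contact structure has an equation of the same kind. The part of a wall is played by a transverse annulus foliated by Legendrian circles, which we cut open and reglue with a Dehn twist. Three things need to be done. The annulus must meet every short orbit segment, although it is embedded and must close up globally. A single twist must be strong enough to overcome the focusing everywhere. Finally, the homotopy class of the core must be under control.

\subsection{Earlier constructions}

Regluing a transverse annulus by a twist goes back to Handel--Thurston \cite{HT} and Goodman \cite{Goo}. Foulon--Hasselblatt \cite{FH} gave a contact version. Salmoiraghi \cite{Sal} twists along Legendrian knots transverse to a projectively Anosov flow, and interprets the operation as Legendrian surgery; our construction~\ref{twist} is the same local operation. Tsang \cite{Tsa} treats such twists systematically for pseudo--Anosov flows. Recently, B\'eguin--Bonatti--Ma--Yu \cite{BBMY} have constructed Anosov flows on many fibered hyperbolic manifolds, and Barthelm\'e--Salmoiraghi--Tsang \cite{BST} have related any two transitive Anosov flows with orientable foliations by Goodman surgeries and bicontact padding.

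The surgeries just mentioned start from flows which are already at least projectively hyperbolic. Ours starts from an arbitrary contact structure with trivial Euler class, possibly overtwisted, on an arbitrary manifold.

On the flexible side, Asaoka--Dufraine--Noda \cite{ADN} realize every plane field with trivial Euler class by a bi--contact structure, that is, by a \emph{projectively} Anosov flow. Every closed oriented $3$--manifold is homology cobordant to an irreducible one \cite{Liv}, to a hyperbolic one \cite{Mye}, and to a Stein fillable one \cite{Muk}. Theorem B gives the analogue of both kinds of result for Anosov flows.

\subsection{Statement of results}

Following \cite{Mit,ET}, say that a contact structure \emph{supports} an Anosov flow if it is tangent to the flow and transverse to the weak stable and weak unstable foliations. It is then homotopic to the tangent field of either foliation. Contact surgery coefficients are measured from the contact framing, so that contact $(-1)$--surgery is Legendrian surgery; see \cite{Gei}.

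\begin{thmA}
Let $\xi$ be a co--oriented contact structure with trivial Euler class on a closed, connected $3$--manifold $M$. Every free homotopy class of loops in $M$ contains a Legendrian knot $K$ with the following property. For every $n\ge1$, the result of contact $(-1/n)$--surgery on $K$ supports a transitive Anosov flow with orientable foliations.
\end{thmA}

In particular, every closed oriented $3$--manifold differs from one with an Anosov flow by integral surgery on a single knot. The freedom in the homotopy class of $K$ lets us cancel this surgery algebraically against a $1$--handle.

\begin{thmB}
Let $\eta$ be an oriented plane field with trivial Euler class on a closed, connected, oriented $3$--manifold $M$. There is a cobordism $W$ from $M$ to a manifold $M'$, with one $1$--handle and one $2$--handle, and a transitive Anosov flow on $M'$, such that:
\begin{enumerate}
\item The inclusion $M\to W$ is a homotopy equivalence. The resulting map $M'\to M$ induces an isomorphism on homology with coefficients in every local system on $M$.
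\item There is an almost complex structure on $W$ whose complex tangencies are homotopic to $\eta$ on $M$, and to the weak stable plane field on $M'$.
\end{enumerate}
If $\eta$ is a positive contact structure, then $W$ can be taken to be a Weinstein cobordism from $\eta$ to a contact structure supporting the flow.
\end{thmB}

Condition (1) says that $M$ is recovered from $M'$ by Quillen's plus construction. Condition (2) says that the two plane fields have the same spin$^c$ structure and the same $d_3$ invariant, and these classify plane fields with trivial Euler class up to homotopy \cite{Gom}. The hypothesis on $\eta$ is necessary, since (1) and (2) identify the two Euler classes. Thus Anosov flows satisfy an existence $h$--principle up to plus construction.

\begin{corC}
Every closed, connected, oriented $3$--manifold is smoothly homology cobordant to one with a transitive Anosov flow. In particular, the existence of such a flow places no restriction on the cohomology ring, the linking form, the Rochlin invariants or, for rational homology spheres, the Heegaard Floer correction terms.
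\end{corC}

These are stable statements. They fall short of a characterization of the manifolds which carry Anosov flows, and we do not show that $M'$ can be taken atoroidal.

\S\ref{legendrian} introduces Legendrian flows and the twisting operation. The main point is lemma~\ref{control}, which supplies Legendrian paths transverse to the flow in every homotopy class. \S\ref{lyapunov} builds a quadratic form which increases along the flow, except for jumps across a prescribed transverse surface. \S\ref{ribbon} is the heart of the paper; there we construct a single embedded annulus containing all the jumps. In \S\ref{twisted} we show that one twist compensates for them, and deduce the theorems. \S\ref{questions} lists some questions.

\subsection{Notation}

Manifolds and flows are smooth, and $\til M$ is the universal cover of $M$. The flow of $X$ is $\phi_t$, and the \emph{length} of an orbit segment is its duration. The normal bundle of $X$ is $N=TM/\R X$, and $v(t)$ is the image of $v\in N$ under the linearized flow. A surface transverse to $X$ has an incoming and an outgoing side; limits from these sides carry the superscripts $-$ and $+$ respectively.

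\section{Legendrian flows}\label{legendrian}

Let $M$ be closed and connected, let $\xi=\ker\alpha$ be a contact structure, and orient $M$ by $\alpha\wedge d\alpha$.

\subsection{Fronts}

\begin{defn}
A \emph{Legendrian flow} is a nowhere zero section $X$ of $\xi$. Put $\beta=\mathcal L_X\alpha=\iota_Xd\alpha$. A vector $v\in\xi$ is \emph{horizontal} if $\beta(v)>0$. A path is horizontal if all its tangent vectors are.
\end{defn}

A Legendrian flow exists exactly when the Euler class of $\xi$ is zero. The forms $\alpha,\beta$ vanish on $X$, and are a coframe for $N$ by the contact condition.

Take a surface transverse to $X$, with coordinates $(x,z)$ such that $\partial_z\notin\xi$. Extend $x$ and $z$ to be constant along short orbit segments through the surface. There are then functions $g$ and $y$ with
\begin{equation}\label{front}
\alpha=g\,(dz+y\,dx),\qquad \beta=(Xg)(dz+y\,dx)+g\,(Xy)\,dx .
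\end{equation}
The contact condition says that $Xy\ne0$. After changing the signs of $z$ and $x$ we may assume $g>0$ and $Xy>0$. We call $(x,y,z)$ \emph{front coordinates}. The horizontal arcs are exactly the curves $y=-z'(x)$ lying over graphs $z=z(x)$, traversed with $x$ increasing. The graph is the \emph{front} of the arc.

Horizontal paths can therefore be modified by modifying their fronts. In this way we can round the corners of a piecewise horizontal path, and move its endpoints slightly. We can also perturb a finite collection of horizontal paths to be embedded, disjoint, and in general position with respect to given curves and surfaces. We use these operations without further comment.

\subsection{Horizontal paths}

A separating torus tangent to $X$ may be crossed by horizontal paths in one direction only. The next lemma removes all such obstacles.

\begin{lem}\label{control}
Every Legendrian flow is homotopic, through sections of $\xi$, to one for which any point of $\til M$ can be joined to any other by a horizontal path.
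\end{lem}

\begin{proof}
Choose a metric on $M$, and measure angles in $\xi$ from $X$, so that the horizontal vectors are those with angle in $(0,\pi)$. Write $X^\theta$ for $X$ rotated by $\theta$.

Call a Legendrian path \emph{upright} if its angle stays in $(\pi/4,3\pi/4)$. In front coordinates this is an open condition on the $2$--jet of the front. So the set of pairs of points in $\til M$ joined by a nonconstant upright path is open. By compactness of $M$ there is an $\epsilon>0$ as follows. For each $p\in\til M$ there are balls $B^\pm(p)$ of radius $\epsilon$, with centers within distance $1$ of $p$, such that upright paths lead from $p$ to every point of $B^+(p)$, and from every point of $B^-(p)$ to $p$.

Next we claim that any two nonempty open subsets of $\til M$ are joined by a Legendrian arc whose angle stays in $(-\pi/8,9\pi/8)$. The three fields
$$X^{-\pi/16},\qquad X^{\pi/2},\qquad X^{17\pi/16}$$
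span $\xi$ positively. Consider the points reached from a given point by concatenating forward orbit segments of these fields. The closure of this set is invariant under the forward flow of any positive combination of them, and hence under the flow of every section of $\xi$. By Chow's theorem the closure is $\til M$. So some concatenation joins the two open sets. After inserting very short segments, we may assume that each corner involves $X^{\pi/2}$. The two directions at a corner are then both horizontal for $X^{-\pi/8}$, or both horizontal for $X^{\pi/8}$. Rounding the corner in front coordinates for that field proves the claim.

By cocompactness, we can choose finitely many such arcs so that any two $\epsilon$--balls with centers at distance at most $3$ are joined by a translate of one of them. We may assume that their projections to $M$ are embedded and disjoint. At each point of these arcs, the angles $\theta\in(-\pi/8,\pi/8)$ for which the arc is horizontal for $X^\theta$ form a nonempty open interval. A partition of unity gives a function $\theta:M\to(-\pi/8,\pi/8)$ such that all the arcs are horizontal for $X^\theta$. Upright paths are horizontal for $X^\theta$ too.

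If $d(p,q)\le1$, we can now travel horizontally from $p$ into $B^+(p)$, along an arc into $B^-(q)$, and on to $q$. The lemma follows by concatenation.
\end{proof}

\subsection{Ribbons}

\begin{defn}
A \emph{ribbon} is an embedded annulus $A$ transverse to $X$, with coordinates $(s,c)\in\R/\Z\times[-1,1]$, such that $\partial_s$ is horizontal and $\alpha(\partial_c)>0$. Its \emph{core} is the Legendrian knot $c=0$.
\end{defn}

A ribbon determines front coordinates $(s,y,c)$ in which $A$ lies in $\{y=0\}$ and $\xi=\ker(dc+y\,ds)$. The incoming side is $y<0$.

\begin{construct}\label{twist}
Let $F:[-1,1]\to\R$ be smooth and nondecreasing, equal to $0$ near $-1$ and to an integer $n\geq 1$ near $1$. Cut $M$ along $A$, and glue the incoming side to the outgoing side by
$$h(s,c)=(s+F(c),\,c).$$
For small $|y|$, the map $h$ extends to
$$(s,y,c)\longmapsto\Big(s+F(c),\ \frac{y}{1-yF'(c)},\ c\Big),$$
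which preserves both $\xi$ and the oriented line field of $X$. Using this extension as a transition map, we obtain a closed contact manifold $(M_F,\xi_F)$ with a Legendrian flow $X_F$, well--defined up to reparameterization.
\end{construct}

The following is known (compare \cite{Sal}). We include a proof to fix the sign.

\begin{lem}\label{surgery}
$(M_F,\xi_F)$ is the result of contact $(-1/n)$--surgery on the core of $A$.
\end{lem}

\begin{proof}
By Gray stability, the contact manifold depends on $F$ only through $n$. So we may assume that the twisting takes place inside a standard neighborhood $V$ of the core, contained in the coordinate chart. Let $V'$ be the reglued solid torus.

Let $\mu$ be the meridian of $V$, and $\lambda$ the contact longitude, which is also the longitude determined by $A$. The coordinates $(c,y,s)$ are positively oriented. A meridian disk of $V'$ consists of the pieces $\{s=0,\ y\le0\}$ and $\{s=F(c),\ y\ge0\}$. Traverse its boundary anticlockwise in the $(c,y)$--plane. Then $c$ decreases along the second piece, so the boundary is $\mu-n\lambda$.

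It remains to see that $V'$ is tight, since contact $(-1/n)$--surgery is defined by the unique tight extension over the new solid torus. Put $y=\tan\vartheta$, and regard $V$ as a subset of $\R/\Z\times\R^2$ with the tight contact form $\cos\vartheta\,dc+\sin\vartheta\,ds$. This space is a cover of the space of contact elements of the $(s,c)$--annulus. So $h$ lifts to a contactomorphism $\til h$, which preserves each side of $\{\vartheta=0\}$. The inclusion on $\{y\le0\}$ and $\til h^{-1}$ on $\{y\ge0\}$ together give a contact embedding of $V'$.
\end{proof}

\section{Lyapunov forms}\label{lyapunov}

\subsection{A criterion for hyperbolicity}

The use of monotone quadratic forms is due to Lewowicz \cite{Lew} and Wojtkowski \cite{Woj}. We need a version which allows discontinuities.

\begin{lem}\label{criterion}
Consider a nonsingular flow on a closed $3$--manifold. Let $Q$ be a bounded field of indefinite quadratic forms on its normal bundle, not necessarily continuous. Suppose there is a $k>0$ such that
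$$Q(v(T))-Q(v(0))\ \ge\ k\int_0^T|v(t)|^2\,dt$$
for all $v$ and all $T\ge0$. Then the flow is Anosov, and $Q$ is positive on the unstable direction and negative on the stable direction.
\end{lem}

\begin{proof}
The flow carries the closed cones $\{Q\ge0\}$ into each other. By compactness of the projective line, each fiber contains a nonzero $v$ with $Q(v(t))\ge0$ for all $t\in\R$. Applying the hypothesis on $[t-1,t]$ shows that $Q(v(t))$ is uniformly comparable to $|v(t)|^2$. Applying it on $[t,t+1]$ then gives $Q(v(t+1))\ge(1+k')\,Q(v(t))$ for a uniform $k'>0$. So $|v(t)|$ grows at a uniform exponential rate.

Symmetrically, each fiber contains a nonzero vector with $Q(v(t))\le0$ for all $t$, and this vector decays at a uniform exponential rate. The normal bundle has rank $2$, so these vectors span an invariant hyperbolic splitting of it. A nonsingular flow on a closed manifold whose linear Poincar\'e flow is hyperbolic is Anosov \cite{Doe}.
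\end{proof}

\subsection{The sawtooth}

Fix a Legendrian flow $X$. For $v\in N$ put $u=\alpha(v(t))$ and $w=\beta(v(t))$. Since $\mathcal L_X\beta$ vanishes on $X$, there are smooth functions $a,b$ on $M$ with
$$u'=w,\qquad w'=aw+bu .$$
Choose constants
$$B>\max_M\Big(|b|+\tfrac14(|a|+2)^2\Big),\qquad \tau=1/B .$$
Suppose that $\psi$ is a function along an orbit segment, with $|\psi|\le1$ and $\psi'=B$. Then the form
\begin{equation}\label{Q}
Q=uw+\psi u^2
\end{equation}
has derivative
\begin{equation}\label{Qprime}
Q'=w^2+(a+2\psi)\,uw+(b+B)\,u^2 ,
\end{equation}
which is uniformly positive definite. Note that $Q$ is indefinite, and vanishes on the line $\xi/\R X$.

\begin{lem}\label{nofocus}
If $v\in\xi/\R X$ is nonzero, then $v(t)\notin\xi/\R X$ for $0<t\le\tau$.
\end{lem}

\begin{proof}
Take $\psi=Bt$. Then $Q(v(t))>Q(v(0))=0$, so $u(t)\neq0$.
\end{proof}

In other words, if two horizontal arcs are joined by an orbit segment of length at most $\tau$, then their projections along the flow cross transversely.

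A bounded $\psi$ cannot increase forever, so it has to be reset from time to time.

\begin{lem}\label{sawtooth}
Let $P$ be a compact embedded surface transverse to $X$, whose interior meets every open orbit segment of length $\tau$. There are a compact set $C$ in the interior of $P$ and a function $\psi:M\to[0,1]$ with the following properties. On $M\setminus C$ the function $\psi$ is smooth and $X\psi=B$. Along $P$ it has one--sided limits $\psi^\pm$.
\end{lem}

\begin{proof}
By compactness there is a smooth $\chi:P\to[0,1]$, with support $C$ in the interior of $P$, such that every open orbit segment of length $\tau$ meets the interior of $\{\chi=1\}$. Define
$$\psi(p)=B\int_0^\infty\ \prod_{q\,\in\,P\cap\phi_{[-t,0]}(p)}\big(1-\chi(q)\big)\ dt ,$$
with one factor for each crossing. The integrand vanishes for $t\ge\tau$, so $0\le\psi\le1$. The crossings in the interior of $P$ vary smoothly with $p$, and those near $\partial P$ contribute the factor $1$. So $\psi$ is smooth off $C$, and has one--sided limits along $P$. Flowing $p$ forward for a time $\delta$ without meeting $C$ adds $B\delta$ to $\psi$.
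\end{proof}

\section{Constructing the ribbon}\label{ribbon}

From now on $X$ satisfies the conclusion of lemma~\ref{control}, and $B,\tau$ are as above. We also fix a free homotopy class of loops in $M$.

We first block the flow by small transverse rectangles. Then we cut narrow gaps in the rectangles, without unblocking the flow. Finally we join the remaining strips end to end, by horizontal arcs which pass through the gaps.

\subsection{Tiles}

A \emph{tile} is a rectangle $\{y=0,\ |x|\le1,\ |z|\le1\}$ in some front coordinates. Its \emph{leaves} are the horizontal arcs on which $z$ is constant, and its \emph{ends} are the sides $x=\pm1$. Any surface transverse to $X$ contains arbitrarily small tiles around each interior point, as one sees by straightening its characteristic foliation.

\begin{lem}\label{tiles}
There is a finite collection of disjoint tiles such that every open orbit segment of length $\tau$ meets the interiors of at least three of them.
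\end{lem}

\begin{proof}
By compactness there are small closed transverse disks $D_1,\dots,D_k$, possibly intersecting, and a $\delta>0$, such that each segment $\phi_{(\delta,\tau-\delta)}(p)$ meets at least three of the disks. Each $D_i$ lies in the interior of a transverse disk $\widehat D_i$. Shrinking $\delta$, we may assume that $\phi_{[-\delta,\delta]}(\widehat D_i)$ is an embedded flow box.

We replace the disks by tiles one at a time. For $p\in D_i$, the arc $\phi_{(-\delta,\delta)}(p)$ meets the tiles already chosen in a finite set. So for some $|t|<\delta$ there is a tile in $\phi_t(\widehat D_i)$, around $\phi_t(p)$, which misses them. The interiors of finitely many such tiles project along the flow to cover $D_i$. Perturbing the times $t$ to be distinct makes these tiles disjoint.
\end{proof}

Fix such a collection. Call a finite set $S$ of leaves \emph{sparse} if no closed orbit segment of length $\tau$ meets leaves of $S$ in three different tiles.

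\begin{lem}\label{sparse}
If $S$ is sparse, then so is $S\cup\{L\}$ for all but finitely many leaves $L$.
\end{lem}

\begin{proof}
By lemma~\ref{nofocus} and compactness, two leaves in different tiles are joined by only finitely many orbit segments of length at most $\tau$. Take all such segments between leaves of $S$, and prolong each by $\tau$ in both directions. They meet the tiles in finitely many points. Any leaf $L$ which misses these points will do.
\end{proof}

\subsection{Trunks}

A \emph{chord} of a horizontal path is an orbit segment of length at most $\tau$ with both endpoints on the path. By lemma~\ref{nofocus}, chords persist under small perturbations of the path. By lemma~\ref{control} there is a horizontal arc $\zeta$ which has a chord disjoint from the tiles, with endpoints in the interior of $\zeta$. We put $\zeta$ in general position with respect to the tiles, and use a point of $\zeta$ as the basepoint.

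\begin{lem}\label{trunks}
After a small perturbation of $\zeta$, there are a sparse set $S_0$ and a neighborhood $U$ of the ends of the tiles with the following properties.
\begin{enumerate}
\item Every leaf $L$ lies on a null--homotopic horizontal loop $\gamma_L$ containing $\zeta$. Apart from its passage along $L$, this loop meets the tiles only in leaves of $S_0$. It meets $U$ only in $L$ and its straight prolongation.
\item The chosen free homotopy class contains a horizontal loop $\gamma_*$ which contains $\zeta$, misses $U$, and meets the tiles only in leaves of $S_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $\rho>0$ so small that the tiles remain disjoint when prolonged to $|x|\le1+2\rho$. Given a leaf $L_0$, use lemma~\ref{control} to join the ends of its prolongation to those of $\zeta$ by two horizontal arcs, making a null--homotopic loop. Perturb the two arcs so that they miss the boundaries of the tiles and cross the tiles transversely.

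The same two arcs serve for every leaf $L$ near $L_0$. Indeed, over $1+\rho\le|x|\le1+2\rho$ we can bend the prolongation of $L$ to join that of $L_0$, and this bend takes place away from the tiles. By compactness, finitely many arcs serve for all the leaves. Construct $\gamma_*$ in the same way, and call these arcs, together with $\zeta$ and the rest of $\gamma_*$, the \emph{trunks}.

The trunks cross the tiles in finitely many points. At each one, $z$ has a nondegenerate critical point along the front. Adding a small constant to $z$ near that point moves the crossing to any nearby leaf. So by lemma~\ref{sparse} we can arrange, one crossing at a time, that the leaves containing the crossings form a sparse set $S_0$. Let $U$ be a small neighborhood of the ends of the tiles which misses the trunks and the bends.
\end{proof}

Shrinking $U$, we may assume that it is disjoint from a neighborhood of the chord of $\zeta$. Fix a smooth $\sigma:\R\to[0,1]$, equal to $1$ on $[-1,1]$, whose support is so close to $[-1,1]$ that the corresponding prolongations of the tiles lie in $U$.

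\subsection{The ribbon}

Everything chosen so far is now fixed. The ribbon depends on two further small parameters, first $r$ and then $\epsilon$.

\begin{construct}\label{ribbon_construct}
By lemma~\ref{sparse}, enlarge $S_0$ to a sparse set $S$ which cuts the tiles into pieces of width less than $2r$. Each open orbit segment of length $\tau$ meets the interiors of three tiles, so it meets one of them at a point not on a leaf of $S$. By compactness, it still does so after thin open neighborhoods of these leaves are deleted. Delete neighborhoods this thin, and of total width less than half that of the tiles. Call the remaining closed rectangles $P_1,\dots,P_m$ the \emph{strips}. The strip $P_i$ has a central leaf $L_i$, and half--width $r_i<r$.

Apply lemma~\ref{sawtooth} to the union of the strips. This gives a function $\psi$, and a form $Q$ defined by equation~\eqref{Q}.

Concatenate $\gamma_*,\gamma_{L_1},\dots,\gamma_{L_m}$, and perturb the result, away from the strips and $U$, to an embedded horizontal knot $K$. Then $K$ lies in the chosen free homotopy class, and $K\cap P_i=L_i$. We call the arcs of $K$ between consecutive $L_i$ the \emph{connectors}. Each connector runs along $\zeta$, so it has a chord which misses the tiles and $U$. By general position, the interior of this chord misses $K$.

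Choose front coordinates along $K$, with $x$ in a circle and $K=\{y=z=0\}$. Near $P_i$ and its prolongation, take them to agree up to translation with the coordinates of the tile. Let $x_i$ be the midpoint of $L_i$, and put
$$\varphi(x)=\epsilon+\sum_i\,(r_i-\epsilon)\,\sigma(x-x_i),$$
$$A=\big\{\,z=c\,\varphi(x),\quad y=-c\,\varphi'(x),\quad |c|\le1\,\big\}.$$
Thus $A$ consists of the strips, a short \emph{taper} at each end of each strip, and thin bands along the connectors. It is transverse to $X$, and the circles on which $c$ is constant are horizontal.
\end{construct}

We check that $A$ is embedded. For small $r$ the tapers lie in $U$. Tapers from the same tile lie over disjoint regions of its $(x,z)$--plane, and $K$ meets $U$ only along the prolonged leaves $L_i$. So the coordinate map, which is a local diffeomorphism, is injective on the compact limit of $A$ as $\epsilon\to0$. It is therefore injective on $A$ for small $\epsilon$.

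The total area of the strips is bounded below, while their widths are small. The next lemma exploits this: it chooses $s$ proportional to area, and finds that $Q$ is nearly constant. We identify $N$ with $TA$ along $A$, and write $\delta s,\delta c$ for the components of a vector. Put $\theta=1/100$.

\begin{lem}\label{normal_form}
If $r$ and then $\epsilon$ are small enough, there is a coordinate $s$ making $A$ a ribbon with core $K$, such that:
\begin{enumerate}
\item On the two sides of $A$,
$$Q^\pm=\mathcal A(c)\,\big(\delta s\,\delta c+q^\pm(s,c)\,\delta c^2\big),\qquad \mathcal A>0,\quad |q^\pm|\le\theta .$$
\item Near $\partial A$, the functions $q^+$ and $q^-$ are equal and smooth.
\item The coordinate $s$ varies by at most $\theta$ on the part of $A$ over any one $L_i$, and on the part over any one connector.
\end{enumerate}
\end{lem}

\begin{proof}
On $A$ we have $dz+y\,dx=\varphi\,dc$. So equations~\eqref{front} and \eqref{Q} give
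$$Q^\pm=\kappa\,\varphi\,\delta x\,\delta c+\kappa^\pm\varphi^2\,\delta c^2,
\qquad\text{where}\quad \kappa=g^2\,Xy>0,\quad \kappa^\pm=g\,Xg+g^2\psi^\pm .$$

Below, constants implied by $O(\cdot)$ depend only on the tiles, their coordinates, and $\sigma$. On the strips and tapers we are using the coordinates of the tiles, and $|\varphi|+|\varphi'|=O(r)$. Since $0\le\psi\le1$, it follows that
\begin{equation}\label{small}
\partial_c\log\kappa=O(r),\qquad \kappa^\pm\varphi^2=O(r^2).
\end{equation}
On the bands the coordinates depend on $K$, but there $\varphi=\epsilon$. So \eqref{small} holds on the bands too, once $\epsilon$ is small.

Let $\ell(x,c)=\int_0^x\kappa\varphi\,dx$, and let $\mathcal A(c)$ be the same integral around the whole circle. The strips fill at least half the width of the tiles, so $\mathcal A$ is bounded below independently of $r$. By \eqref{small}, both $\partial_c\ell$ and $\mathcal A'$ are $O(r)\mathcal A$.

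Define $s=\ell/\mathcal A\in\R/\Z$. Then
$$\kappa\varphi\,\delta x=\mathcal A\,\delta s+(s\mathcal A'-\partial_c\ell)\,\delta c .$$
This gives the formula in (1), with
$$q^\pm=\big(s\mathcal A'-\partial_c\ell+\kappa^\pm\varphi^2\big)/\mathcal A=O(r).$$

The function $\psi$ is smooth away from a compact set in the interior of the strips, which gives (2). For (3), note that a strip or a taper has $s$--length $O(r)$, that the $s$--length of the bands tends to $0$ with $\epsilon$, and that $\partial_cs=O(r)$ at fixed $x$.
\end{proof}

We need one more consequence of taking $\epsilon$ small. Consider the chord of a connector, running from $p$ to $p'$. Project a short arc of $K$ around $p'$ backward along the flow. By lemma~\ref{nofocus}, the projection crosses the band at $p$ transversely. The interior of the chord misses $K$, the strips and the tapers. So for small $\epsilon$:
\begin{enumerate}
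\item[($*$)] The part of $A$ over each connector contains an arc joining the two components of $\partial A$, such that the forward orbit of each point of the arc next meets $A$ over the same connector.
\end{enumerate}
We fix $r$ and $\epsilon$ for which lemma~\ref{normal_form} and ($*$) hold.

\section{The twisted flow}\label{twisted}

\subsection{Hyperbolicity}

By lemma~\ref{normal_form} there are $\Lambda>0$ and $0<d\le\min(1/4,1/\Lambda)$ such that, for $|c|\ge1-d$, the functions $q^+$ and $q^-$ agree and are $\Lambda$--Lipschitz in $s$. Choose a smooth nondecreasing $f:[-1,1]\to[0,1]$ which
\begin{enumerate}
\item equals $0$ near $-1$, and is convex on $[-1,-1+d]$;
\item satisfies $f'\ge1/4$ on $[-1+d,1-d]$;
\item equals $1$ near $1$, and is concave on $[1-d,1]$.
\end{enumerate}
Let $n\ge1$, and apply construction~\ref{twist} to $A$ with $F=nf$.

\begin{thm}\label{anosov}
The flow $X_F$ is Anosov, its foliations are orientable, and it is supported by $\xi_F$.
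\end{thm}

\begin{proof}
All the discontinuities of $\psi$ lie in $A$. So by equation~\eqref{Qprime}, between crossings of $A$ the quantity $Q(v(t))$ increases at a rate at least a fixed multiple of $|v(t)|^2$. We show that it does not decrease at a crossing.

The derivative of the gluing map takes $(\delta s,\delta c)$ to $(\delta s+F'\delta c,\ \delta c)$. By lemma~\ref{normal_form}, the change in $Q$ is exactly
$$\mathcal A(c)\,\Big(F'(c)+q^+(s+F(c),c)-q^-(s,c)\Big)\,\delta c^2 .$$
If $|c|\le1-d$, this is nonnegative because $F'\ge1/4>2\theta$. If $c\le-1+d$, convexity gives $F(c)\le d\,F'(c)$, and therefore
$$\big|q^+(s+F(c),c)-q^-(s,c)\big|\le\Lambda F(c)\le F'(c).$$
If $c\ge1-d$, concavity gives $n-F(c)\le d\,F'(c)$. Since $q^\pm$ has period $1$ in $s$, the same estimate follows.

The metric and the time parameter inherited from $M$ are uniformly comparable to smooth ones on $M_F$. So lemma~\ref{criterion} applies, and $X_F$ is Anosov.

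The form $Q$ vanishes on $\xi_F/\R X_F$, and is nonzero on the stable and unstable directions. So $\xi_F$ is transverse to both weak foliations. The normal bundle and its subbundle $\xi_F/\R X_F$ are oriented, so the stable and unstable line bundles are orientable.
\end{proof}

\subsection{Transitivity}

\begin{thm}\label{transitive}
The flow $X_F$ is transitive.
\end{thm}

\begin{proof}
Suppose not. By Smale's spectral decomposition \cite{Sma}, there are an attractor $\Omega_u$ and a repeller $\Omega_s$ which are disjoint. The first is a union of weak unstable leaves, and the second of weak stable leaves. An orbit which missed $A$ would be an orbit of $X$ missing the strips, so both sets meet $A$.

The form $Q^-$ is positive on the unstable direction. So weak unstable leaves meet the incoming side of $A$ in graphs $s=s_u(c)$ over $[-1,1]$, with $s_u'>-\theta$. Similarly, weak stable leaves meet the outgoing side in graphs $s=s_s(c)$ with $s_s'<\theta$. Fix one graph $s_s$ in $\Omega_s$, and let $s_u$ be any graph in $\Omega_u$. Regard both as real valued, and write $\Delta$ for the total change over $[-1,1]$.

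Since $\Omega_u$ and $\Omega_s$ are disjoint, the function $s_u+F-s_s$ takes no integer value. Hence
$$\Delta s_u+n-\Delta s_s<1,\qquad\text{while}\qquad \Delta s_u>-2\theta,\quad \Delta s_s<2\theta .$$
This is already a contradiction if $n\ge2$, so assume $n=1$.

In this case $\Delta s_u<2\theta$. Together with $s_u'>-\theta$, this shows that $s_u$ stays within $4\theta$ of $s_u(-1)$. Moreover $s_u+F-s_s$ increases by more than $1-4\theta$ without taking an integer value, so $s_u(-1)$ is within $4\theta$ of $s_s(-1)$ modulo $\Z$. Thus $\Omega_u$ meets the incoming side of $A$ only in the region
$$I=\big\{\,|s-s_s(-1)|\le8\theta\ \ \mathrm{mod}\ \Z\,\big\}.$$

On the outgoing side, $\Omega_u$ contains the curve $s=s_u(c)+F(c)$. This curve starts in $I$, goes once around the annulus, and ends in $I$. It therefore meets every arc outside $I$ which joins the two components of $\partial A$. By lemma~\ref{normal_form}(3), the part of $A$ over some connector is disjoint from $I$. The curve meets the arc which ($*$) provides for this connector. The forward orbit of the intersection point lies in $\Omega_u$, and arrives at the incoming side of $A$ outside $I$. This is a contradiction.
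\end{proof}

\begin{proof}[Proof of theorem A]
Since the Euler class of $\xi$ is zero, there is a Legendrian flow $X$, and we may assume that it satisfies the conclusion of lemma~\ref{control}. Construction~\ref{ribbon_construct} gives a ribbon whose core $K$ lies in the prescribed free homotopy class, and does not depend on $n$. By lemma~\ref{surgery}, $(M_{nf},\xi_{nf})$ is the result of contact $(-1/n)$--surgery on $K$. Now apply theorems~\ref{anosov} and \ref{transitive}.
\end{proof}

\subsection{Homology cobordisms}

\begin{proof}[Proof of theorem B]
By the theorem of Lutz and Martinet, $\eta$ is homotopic to a positive contact structure $\xi$; see \cite{Gei} for this and for Weinstein handles. Attach a Weinstein $1$--handle to $M\times[0,1]$. The new boundary is the contact connected sum of $(M,\xi)$ with the standard $S^1\times S^2$, and has trivial Euler class.

Apply theorem A to this manifold, with $n=1$ and the free homotopy class of $S^1\times\{\text{point}\}$. Attach a Weinstein $2$--handle along the resulting knot. We obtain a Weinstein cobordism $W$ from $(M,\xi)$ to a contact manifold $(M',\xi')$ which supports a transitive Anosov flow. Any almost complex structure compatible with this Weinstein structure satisfies (2).

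Up to homotopy, $W$ is obtained from $M\vee S^1$ by attaching a disk along the $S^1$ summand. So $M\to W$ is a homotopy equivalence. For any local system $\mathcal V$ on $W$, Poincar\'e--Lefschetz duality gives
$$H_i(W,M';\mathcal V)\cong H^{4-i}(W,M;\mathcal V)=0 .$$
This proves (1).
\end{proof}

We remark that $c_1(W)=0$, and that $W$ has Euler characteristic and signature zero. This is why the two plane fields have the same $d_3$ invariant.

\begin{proof}[Proof of corollary C]
Every closed oriented $3$--manifold is parallelizable, and so has a plane field with trivial Euler class. Apply theorem B. The invariants listed are preserved by smooth homology cobordism.
\end{proof}

\section{Beyond homology cobordism}\label{questions}

The construction controls the homotopy class of $K$, but not its isotopy class. We close with some questions where this makes a difference.

\medskip
{\noindent\bf Hyperbolic examples:}
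The manifold $M'$ is irreducible, since it carries an Anosov flow. Can the connectors be chosen so that it is atoroidal? Calegari's theorem \cite{Cal} would then apply to its Anosov foliations.

\medskip
{\noindent\bf Branching:}
All our twists have the same sign, which suggests that the resulting foliations are $\R$--covered. Is every plane field with trivial Euler class realized, in the sense of theorem B, by an Anosov foliation with two--sided branching?

\medskip
{\noindent\bf Other Euler classes:}
For a general contact structure, a generic section of $\xi$ vanishes along a link. Can this link be made into the singular set of a pseudo--Anosov flow? One would hope to realize every plane field, up to plus construction, by a taut foliation containing a very full genuine lamination.

\end{document}
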